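# Periodic families of diffeomorphisms and of positive scalar curvature metrics in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct elements of order two in $\pi_i\mathrm{Diff}_\partial(D^4)$ for all $i\equiv 0,1,2,7 \pmod 8$ with $i\ne7$. They remain nontrivial in the space of positive scalar curvature metrics on any spin rational homology 4-sphere, at every base point. We show that the spaces of such metrics on $\mathbb{CP}^2$ and $S^2\times S^2$ are not 1-connected, and that this failure recurs with period eight. For every connected sum of copies of $S^2\times S^2$ and $\overline{\mathbb{CP}}{}^2$, the space has nonzero homotopy groups in infinitely many degrees. The main tool is a characteristic class in real K-theory extracted from the families Bauer–Furuta invariant.

## 1. Introduction

Let $\mathcal R^+(X)$ be the space of metrics of positive scalar curvature (psc) on a closed manifold $X$. Let $\mathcal D$ be the group of diffeomorphisms of $D^4$ that are the identity near the boundary. If $X$ is a 4-manifold, an embedded disc and a metric $g\in\mathcal R^+(X)$ give an orbit map $\mathcal D\to\mathcal R^+(X)$.

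Szymik [Sz] turned the Bauer–Furuta invariant [BF] into a universal characteristic class of families of 4-manifolds, in order to study their diffeomorphism groups. We show that its $\mathrm{Pin}(2)$-equivariant version detects infinite periodic families already for $S^4$.

### Previous results

In high dimensions, the index of the Dirac operator detects 8-periodic families in $\pi_*\mathcal R^+(X)$ for spin $X$. This is due to Hitchin [Hi], Crowley–Schick–Steimle [CSS] and Botvinnik–Ebert–Randal-Williams [BER]. In dimension three, $\mathcal R^+(X)$ is empty or contractible [BK]. In dimension four the following was known.

* Ruberman [Ru], Konno [Ko] and Auckly–Ruberman [AR] found nontrivial homotopy in $\mathcal R^+(X)$ for certain $X$ with large $b_2$, in a range of degrees depending on $X$.
* Watanabe [Wa] found elements of infinite order in the higher homotopy groups of $\mathcal D$.
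* Kang–Park–Taniguchi [KPT] recently proved that $\pi_0\mathcal D\neq0$, using an invariant of Lin–Mukherjee [LM]. They showed that $\mathcal R^+(S^4)$ is disconnected and that each component has nontrivial fundamental group. They also showed that the round component has nonzero homotopy groups in infinitely many degrees, which their theorem does not specify.

To my knowledge, no infinite family of torsion in $\pi_*\mathcal D$ was known. Nor was it known whether $\mathcal R^+(\mathbb{CP}^2)$ or $\mathcal R^+(S^2\times S^2)$ is contractible.

### New results

**Theorem A.** *Let $i\ge 0$ satisfy $i\equiv0,1,2,7\pmod 8$ and $i\ne7$. There is an element $\vartheta_i\in\pi_i\mathcal D$ of order two with the following property. For every closed spin rational homology 4-sphere $X$ and every $g\in\mathcal R^+(X)$, the image of $\vartheta_i$ in $\pi_i(\mathcal R^+(X),g)$ is nontrivial. For $i\equiv 0,1\pmod 8$, the element $\vartheta_i$ generates a direct summand.*

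The orbit of the round metric consists of round metrics. So the spaces of metrics of positive Ricci curvature and of positive sectional curvature on $S^4$ also have nontrivial homotopy in all these degrees. Hitchin's index difference cannot detect these classes, because its target $KO_{i+5}$ has no torsion in these degrees.

Put $X_{b,l}=\#^b(S^2\times S^2)\,\#^l\,\overline{\mathbb{CP}}{}^2$, and let $g_0$ be the Gromov–Lawson connected sum of the standard metrics.

**Theorem B.** *Let $X$ be $S^2\times S^2$ or $\#^l\mathbb{CP}^2$. For every $k\geq0$, at least one of $\pi_{8k}(\mathcal R^+(X),g_0)$ and $\pi_{8k+1}(\mathcal R^+(X),g_0)$ is nontrivial. In particular, $\mathcal R^+(X)$ is not 1-connected.*

**Theorem C.** *For all $b,l\ge0$ and $N\ge1$ there is an $i$ with $N\le i\le 2N+2b+5$ such that $\pi_i(\mathcal R^+(X_{b,l}),g_0)\neq0$.*

Since $\mathcal R^+$ does not depend on the orientation, Theorem C covers $\#^b(S^2\times S^2)$ for all $b$, and $\#^p\mathbb{CP}^2\#^q\overline{\mathbb{CP}}{}^2$ for all $p\ne q$. We do not treat $p=q>0$, and we do not decide which alternative holds in Theorem B.

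A *disc bundle* $E$ over $B$ means a bundle with fibre $D^4$ and structure group $\mathcal D$. We write $X\#E$ for the associated bundle with fibre $X$. We will define a characteristic class $y(E)\in KO(B)$. Theorems A and B follow from the next result.

**Theorem D.** *For every $k\ge0$ there is a disc bundle $E$ over $M_k=\Sigma^{8k}\mathbb{RP}^2$ such that $y(E)$ generates $\widetilde{KO}(M_k)\cong\mathbb Z/4$.*

These bundles are built by letting many copies of one bundle over $\mathbb{RP}^2$ move around each other inside $D^4$. A gluing theorem expresses their invariants through power operations. The idea of propagating an order-two class by unstable periodicity comes from the high-dimensional work [CSS]. The cut-off used in the gluing argument goes back to Bauer [Bau].

### Inputs from real Seiberg–Witten theory

Let $\iota$ be an orientation-preserving involution of a closed 4-manifold with $b_1=0$. Assume that its fixed set is a nonempty surface and that it acts trivially on $H^+$. Let $I$ be a compatible antilinear involutive lift of $\iota$ to a spin$^c$ structure of Dirac index zero. The $I$-fixed part of the Bauer–Furuta map is then a map between spheres of equal dimension. The absolute value of its degree is Miyazawa's *real degree* [Mi]. We use two facts about it.

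**(I1)** [KPT] The standard $S^4$ has a smooth involution $\tau$, with fixed set a 2-sphere, whose real degree is $3$. It is the deck involution of the double cover branched along a Cappell–Shaneson 2-knot.

**(I2)** [Mi], [Bar] The real degree is multiplicative under equivariant connected sum at fixed points.

## 2. The monopole map and its KO-degree

Base spaces are finite CW complexes, up to homotopy equivalence. Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$, and let $\lambda$ be its real sign representation.

### 2.1 Admissible maps

Let $\mathcal U,\mathcal V$ be Hilbert bundles and $H$ a finite-dimensional vector bundle over $B$. An *admissible map* is a continuous fibre-preserving map
$$F=(D+C,\,h):U\longrightarrow\mathcal V\oplus H,$$
defined on an open neighbourhood $U\subset\mathcal U$ of the zero section, such that:

* $D$ is linear Fredholm of index zero;
* $C$ and $h$ take bounded sets to relatively compact sets;
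* $F^{-1}(0)$ is compact.

A *homotopy* is an admissible map over $B\times[0,1]$. *Equivalence* is generated by homotopy, linear isomorphism of bundles, shrinking $U$ around the zero set, and direct sum with a linear isomorphism.

We use finite-dimensional approximation as in [BF], [Sz]. Choose a closed bounded neighbourhood $\Omega\subset U$ of the zero set and the zero section. Then $|F|\geq\varepsilon>0$ on the frontier of $\Omega$. Choose a finite-dimensional subbundle $W\subset\mathcal V$, transverse to $D$, with $|(1-\mathrm{pr}_W)C|<\varepsilon$ on $\Omega$. Put $V=D^{-1}W$. Then $F$ is equivalent to
$$f=(D+\mathrm{pr}_WC,\,h):V\cap\operatorname{int}\Omega\longrightarrow W\oplus H .$$
The construction also applies to homotopies. So equivalent finite-dimensional maps are joined by a finite-dimensional homotopy, after adding linear isomorphisms.

Call $F$ *quaternionic* if $\mathcal U,\mathcal V,D$ are quaternionic, $H=B\times\lambda^{\oplus b}$, and $F$ is $G$-equivariant. Equivalences and approximations are then required to respect this structure.

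### 2.2 The monopole map

Consider a bundle over $B$ of closed connected oriented 4-manifolds with $b_1=0$. Give it a fibrewise metric, a spin$^c$ structure of Dirac index zero, and a spin$^c$ connection $A_0$. We normalise curvature so that $F_{A+a}=F_A+da$.

Let $\pi$ be the projection of imaginary self-dual forms onto the bundle $H$ of harmonic ones. Let $P\omega$ be the coexact solution of $d^+P\omega=\omega-\pi\omega$. Let $q$ be the quadratic term of the Seiberg–Witten equations. Define
$$F(\phi)=\big(D_{A_0}\phi+(Pq(\phi))\cdot\phi,\ \pi q(\phi)\big),\qquad L^2_5(S^+)\longrightarrow L^2_4(S^-)\oplus H. \tag{1}$$

This is equivalent to the usual monopole map $(a,\phi)\mapsto(D_{A_0+a}\phi,\ d^+a-q(\phi))$ in Coulomb gauge. Indeed, substitute $a=a'+Pq(\phi)$ and scale the term $a'\cdot\phi$ to zero. The zero set does not change, and the linear isomorphism $a'\mapsto d^+a'$ splits off.

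Suppose that $D_A\phi=0$ and $F_A^+=\chi q(\phi)+\mu$, where $\chi\geq0$ is a function. The Weitzenböck formula shows that at a nonzero maximum of $|\phi|$,
$$\tfrac14s-c_1|\mu|+c_2\chi|\phi|^2\le0. \tag{2}$$
Here $s$ is the scalar curvature and $c_1,c_2>0$ are universal constants. With elliptic bootstrapping, (2) shows that $F$ is admissible. Its equivalence class does not depend on the metric or on $A_0$.

For a spin family we take $A_0$ to be the spin connection. Then $F$ is quaternionic, provided $H$ is trivial as a vector bundle.

We also allow *twisted* spin$^c$ structures. These are given locally over $B$, with transition isomorphisms that may be antilinear. The equations are invariant under such isomorphisms, so (1) is still an admissible map of real Hilbert bundles.

**Lemma 2.1.** *If the family has a fibrewise psc metric, then $F$ is equivalent to a map $(D,\zeta)$, where $\zeta$ is a section of $H$ and $D$ is invertible wherever $\zeta$ vanishes. For a spin family one can take $\zeta=0$, and the equivalence is $G$-equivariant.*

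*Proof.* Use the psc metric. Replace $A_0$ by $A_0-PF^+_{A_0}$, so that $F_{A_0}^+$ is harmonic. Subtract $\theta F^+_{A_0}$ from the second component of (1), for $0\le\theta\le1$. This is a homotopy by (2).

Next replace $q$ by $\theta q$, and let $\theta$ decrease from $1$ to $0$. A zero now solves $D_A\phi=0$ and $F_A^+=\theta q(\phi)$, so $\phi=0$ by (2). At the end we have the map $(D_{A_0},-F^+_{A_0})$. Wherever $F^+_{A_0}=0$, the operator $D_{A_0}$ is injective, hence invertible. ∎

### 2.3 The degree

Let $f$ be a finite-dimensional quaternionic admissible map from $V$ to $W\oplus\lambda^{\oplus b}$. Stabilise so that the common quaternionic rank $r$ of $V$ and $W$ is even and positive.

The group $Sp(r)\times Sp(1)$ is simply connected, so $V$ and $W$ have canonical $G$-equivariant spin structures. They therefore have Thom classes $u_V,u_W$ in compactly supported $KO_G$ [At2]. Let $\kappa\in KO_G(\lambda)$ be the class of the tautological map $\mathbb R\to\lambda$ over the space $\lambda$. It restricts to $1-\lambda$ at the origin. Define $\deg f\in KO_G(B)$ by
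$$f^*(u_W\,\kappa^b)=\deg f\cdot u_V, \tag{3}$$
where the left side is extended by zero to all of $V$.

The degree is natural in $B$, multiplicative under direct sums, and invariant under equivalence. A linear isomorphism has degree $1$. The degree of a spin family is the degree of its map (1).

Write $z$ for the standard character of $S^1$, and put $h_m=\mathrm{Ind}_{S^1}^Gz^m$. The isotypic decomposition is
$$KO_G(B)=KO(B)\oplus KO(B)\lambda\oplus\bigoplus_{m\ge1}K_m(B)\,h_m ,$$
where $K_m=KO$ for even $m$ and $K_m=KSp$ for odd $m$. Define $y(f)\in KO(B)$ to be **minus the coefficient of $\lambda$** in $\deg f$.

**Lemma 2.2.** *Let $f$ be quaternionic, with $b=0$.*

1. *If $V$ and $W$ are stably trivial, then $\deg f=1+(1-\lambda)y(f)$, the class $y(f)$ is torsion, and $\psi^3y(f)=y(f)$. In particular, $\deg f=1$ over a point.*
2. *If $K(B)$ is torsion-free, then the complexification of $y(f)$ is zero.*

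*Proof.* Equivariance gives $f(0)=0$. Restricting (3) to the zero section therefore gives a relation between Euler classes:
$$e(W)=\deg f\cdot e(V). \tag{4}$$

(1) We may assume $V=W=\mathbb H^r$. Then $e=(2-h_1)^r$ annihilates $\deg f-1$, and $e$ equals $h_r$ plus terms of lower weight.

Suppose an element has highest nonzero component $a h_m$ with $m\ge1$. Its product with $e$ has component $a h_{m+r}$, so the product is nonzero. The product $(a+a'\lambda)e$ has component $(a+a')h_r$. Hence the annihilator of $e$ lies in $(1-\lambda)KO(B)$, which gives the formula for $\deg f$.

For $\xi\in RO(G)$ we have $\xi(1-\lambda)=\xi(j)(1-\lambda)$, where $\xi(j)$ is the character value. Since $e(j)=2^r$, it follows that $2^ry=0$.

Write $\psi^3u_V=\rho u_V$ with $\rho\in RO(G)$. Applying $\psi^3$ to (3) gives $\rho\,(\psi^3\deg f-\deg f)=0$. Since $\rho(j)=e(j^3)/e(j)=1$, we get $\psi^3y=y$.

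(2) Complexify (4). Both Euler classes come from $K_{Sp(1)}(B)$, which injects into $K_{S^1}(B)=K(B)[z^{\pm1}]$. There
$$e(V)=z^{-r}\sum_{i=0}^{2r}(-z)^i\Lambda^iV .$$
Its extreme terms are $z^{\pm r}$, with coefficient $1$, and the same holds for $e(W)$. So (4) forces $\deg f|_{S^1}=1$ and $e(W)=e(V)$.

The value of $e(V)$ at $j$ has rank $2^r$, so it is invertible in $K(B)\otimes\mathbb Q$. Hence the value of $\deg f$ at $j$ is also $1$. As $K(B)$ is torsion-free, the complexification of $\deg f$ equals $1$. ∎

For a disc bundle $E$, the family $S^4\#E$ has a canonical spin structure, because each element of $\mathcal D$ has a unique spin lift that is the identity near the boundary. We put
$$\delta(E)=\deg(S^4\#E),$$
and let $y(E)$ be minus its $\lambda$-coefficient.

## 3. Gluing

We need a connected sum formula that allows the monodromy to permute the summands.

Consider a bundle over $B$ whose fibre is a finite disjoint union of punctured closed 4-manifolds, each with $b_1=0$ and Dirac index zero. It carries a spin or twisted spin$^c$ structure. Assume that the ends are isometric to $[0,\infty)\times S^3$, and that $A_0$ is the spin connection there. Assume that each component is of one of two kinds:

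* it has $b^+=0$; or
* it is *positive*, meaning that it has psc everywhere and $A_0$ is a spin connection.

Suppose the ends are paired. Truncate them at $t=T$ and glue them in pairs. We assume that the resulting closed fibres are connected, with $b_1=0$.

**Proposition 3.1.** *The map (1) of the glued family is equivalent to $(\widehat F,0)$. Here $\widehat F$ is the fibrewise direct sum of admissible maps, each constructed from one component alone. On a positive component this map is the invertible Dirac operator. For spin families the equivalence is $G$-equivariant.*

*Proof.* Let $K_S$ be the compact part $\{t\le S\}$ of the fibre. Choose a cut-off function $\chi$ supported in $K_1$. It is to vanish on the positive components and to equal $1$ on the rest of $K_0$. Wherever $\chi<1$, we have $F_{A_0}=0$ and $s\ge s_0$ for a constant $s_0>0$. Fix
$$\Lambda\geq\max\Big(0,\ \sup\,(c_1|F_{A_0}^+|-\tfrac14s)/c_2\Big),\qquad U=\{\phi:\ \sup\nolimits_{K_1}|\phi|^2<\Lambda+1\}.$$

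*Step 1: a local approximate inverse of $d^+$.* Each end is conformal to a punctured flat ball, with radius function $e^{-t}$. On the conformal compactification of a component with $b^+=0$, let $\overline P$ be the coexact right inverse of $d^+$. For $\omega$ supported in $\operatorname{supp}\chi$, put $Q\omega=\beta\overline P\omega$. Here $\beta$ is a cut-off equal to $1$ on $K_{S-1}$ and supported in $K_S$.

The operator $d^+$ is conformally invariant, and $\overline P$ is bounded on $C^0$. The cylindrical norm of a 1-form is $e^{-t}$ times its flat norm. Therefore
$$d^+Q\omega=\omega+R\omega,\qquad \|R\omega\|_{C^0}\le Ce^{-S}\|\omega\|_{C^0},$$
and $R\omega$ is supported in $\{S-1\le t\le S\}$. Fix $S\geq3$ so large that $c_1|R(\chi q(\phi))|<s_0/4$ for all $\phi\in U$.

*Step 2: localising the nonlinear term.* For $T>S$, deform (1) by three successive linear homotopies:

1. replace $q$ by $\chi q$;
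2. replace $P$ by $Q$;
3. scale the $H$-component to zero.

At any zero in $U$, the corresponding connection satisfies
$$F_A^+=F_{A_0}^++\chi'q(\phi)+\theta R(\chi q(\phi)),\qquad \chi\le\chi'\le1,\quad0\le\theta\le1 .$$
By (2), a nonzero maximum of $|\phi|$ can occur only where $\chi=1$, and then
$$|\phi|^2\le\Lambda\quad\text{everywhere}. \tag{5}$$
All zeros of the original map also satisfy (5), so they lie in $U$. By (5), zeros cannot approach the frontier of $U$. By bootstrapping, they form a compact set. So the three deformations are admissible homotopies.

They end at $(D_T+\mathcal N,0)$, where $D_T$ is the Dirac operator and
$$\mathcal N(\phi)=Q(\chi q(\phi))\cdot\phi .$$
This term depends only on $\phi|_{K_S}$ and is supported in $K_S$. The same formula defines $\widehat F=D_\infty+\mathcal N$ on the unglued family, and $\widehat F$ is a direct sum over the components. Its zeros in $U$ also satisfy (5), since $L^2_5$ sections tend to zero at infinity.

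*Step 3: letting $T\to\infty$.* The Dirac operator of $S^3$ is invertible, so $D_\infty$ is Fredholm. Choose finite-dimensional bundles $V',W'$ and linear maps $\alpha,\alpha'$ so that
$$\widetilde D_\infty(\phi,w)=\big(D_\infty\phi+\alpha w,\ \alpha'(\phi,w)\big),\qquad L^2_5\oplus W'\to L^2_4\oplus V',$$
is invertible. By density, we may take $\alpha$ and $\alpha'$ to be given by smooth compactly supported sections. Enlarging $S$ beforehand, we may assume that their supports lie in $K_S$. The same formula then defines $\widetilde D_T$.

We construct a right parametrix for $\widetilde D_T$. Split a section at the middles of the necks and apply $\widetilde D_\infty^{-1}$. Cut off the result between $t=T+1$ and $t=3T/2$, and transplant it to the glued manifold. The error has norm $O(1/T)$. Since $\widetilde D_T$ has index zero, it is invertible for all $T\ge T_0$, for some $T_0$.

Let $\mathcal H$ be the bundle of $L^2_4$ sections supported in $K_S$. The parametrix shows that the restricted inverses
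$$\mathcal H\oplus V'\to L_5^2(K_S)\oplus W'$$
converge in norm, as $T\to\infty$, to the one for $T=\infty$.

In the coordinates $(\psi,v)=\widetilde D_T(\phi,w)$, the map $(D_T+\mathcal N)\oplus\mathrm{id}_{W'}$ becomes
$$(\psi,v)\longmapsto(\psi-\alpha w+\mathcal N(\phi),\ w).$$
Its $\mathcal H^\perp$-component is the $\mathcal H^\perp$-component of $\psi$. Scale that component to zero in the arguments of the other terms. This does not change the zeros, and it splits off the identity of $\mathcal H^\perp$.

What remains is a map $\Phi_T$ from an open subset of $\mathcal H\oplus V'$ to $\mathcal H\oplus W'$. It depends continuously on $T\in[T_0,\infty]$. At a zero we have $w=0$, $\psi=-\mathcal N(\phi)$ and $v=\alpha'(\phi,0)$. By (5) and interior elliptic estimates, these zeros form a compact set over $[T_0,\infty]$. Thus $\Phi_T$ is a homotopy, and $D_T+\mathcal N$ is equivalent to $\widehat F$.

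In the spin case all the linear choices can be made quaternionic. ∎

Any sufficiently large $\Lambda$, and then any sufficiently large $S$, may be used in this proof. So we can use the same constants for finitely many families.

For a disc bundle $E$, let $\widehat F_E$ be the map obtained by attaching a cylindrical end to each fibre. Apply Proposition 3.1 to $S^4\#E$, with a positive cap as the second component. This gives $\deg\widehat F_E=\delta(E)$.

**Corollary 3.2.** *Let $X$ be a closed spin 4-manifold and $E$ a disc bundle.*

1. *If $b_1(X)=b_2(X)=0$, then $\deg(X\#E)=\delta(E)$.*
2. *If $X=S^2\times S^2$, then $\deg(X\#E)=(1-\lambda)\delta(E)$.*

*Proof.* In (1), the punctured $X$ is a constant component, which has degree $1$ by Lemma 2.2. In (2), make the punctured $X$ positive by the Gromov–Lawson construction [GL]. The zero map to $H=\lambda$ pulls $\kappa$ back to $1-\lambda$. ∎

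## 4. Proof of Theorem D

### 4.1 The bundle over $\mathbb{RP}^2$

We write $L$ for the sign character of a cyclic group of even order, and also for the associated line bundles. The group $\widetilde{KO}(\mathbb{RP}^2)\cong\mathbb Z/4$ is generated by $1-L$ [Ad1].

We use the following standard fact. For an equivariant admissible map from a representation $V$ to itself, the character of its degree at a group element $\gamma$ is the mapping degree on $V^\gamma$. To see this, restrict the complexification of (3) to $V^\gamma$. Then cancel the Euler class of $(V^\gamma)^\perp$, whose character at $\gamma$ is nonzero.

The next lemma is a K-theoretic version of the formula in [KPT] relating the Lin–Mukherjee invariant to the real degree.

**Lemma 4.1.** *There is a disc bundle $E_1$ over $\mathbb{RP}^2$ with $\delta(E_1)=1+m(1-\lambda)(1-L)$ for an odd integer $m$.*

*Proof.* Give $S^4$ a $\tau$-invariant metric. The fixed set of $\tau$ has codimension two, so a spin lift $\tilde\tau$ satisfies $\tilde\tau^2=-1$. Take a $G\times\mathbb Z/4$-equivariant approximation $f$ of (1). Its source and target are modules of equal dimension over $\mathbb H\otimes_{\mathbb R}\mathbb C\cong M_2(\mathbb C)$, so we may identify them.

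We compute the character of $\deg f$ at $(\gamma,\tilde\tau^a)$.

* For generic $\gamma\in S^1$ there are no nonzero fixed vectors. By continuity, the character is $1$ for all $\gamma\in S^1$.
* For $\gamma\notin S^1$ and $a$ even, there are no nonzero fixed vectors, so the character is $1$.
* For $\gamma\notin S^1$ and $a$ odd, the element acts as a $G$-conjugate of the real structure $j\tilde\tau$. By (I1), the character is $d_0=\pm3$.

Thus $\deg f=1+\frac{d_0-1}4(1-\lambda)(1-L)$. Integrality forces $d_0=-3$. So the mapping torus of either spin lift of $\tau$ has $y=-(1-L)$, which is nonzero in $\widetilde{KO}(S^1)$.

Since $\mathrm{Diff}^+(S^4)\simeq SO(5)\times\mathcal D$, the involution $\tau$ defines an element of $\pi_1B\mathcal D$ killed by $2$. Extend this element to a map $\mathbb{RP}^2\to B\mathcal D$, and let $E_1$ be the resulting bundle. Quaternionic bundles over $\mathbb{RP}^2$ are trivial, so Lemma 2.2(1) gives the stated form of $\delta(E_1)$. Restriction to $S^1$ shows that $m$ is odd. ∎

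### 4.2 Configurations of discs

Let $\mathcal C(n)$ be the space of $n$ disjoint little 4-discs in $D^4$. A configuration defines a homomorphism $\mathcal D^n\to\mathcal D$, by inserting rescaled diffeomorphisms. This makes $B\mathcal D$ an algebra over the little 4-discs operad.

Hence the map classifying $E_1$ extends to the free algebra on the based space $\mathbb{RP}^2$:
$$Z=\Big(\coprod_n Z_n\Big)\Big/\!\sim\ \longrightarrow B\mathcal D,\qquad Z_n=\mathcal C(n)\times_{\Sigma_n}(\mathbb{RP}^2)^n .$$
The relation deletes discs labelled by the base point. By May's approximation theorem [Ma], $Z\simeq\Omega^4\Sigma^4\mathbb{RP}^2$.

Let $E_n$ be the resulting bundle over $Z_n$. Its fibre is obtained by inserting, into each little disc, the fibre of $E_1$ over the label of that disc.

Let $x\in\widetilde{KO}(Z)$ be the additive extension of $1-L$. That is, $x$ is the restriction of the infinite loop map $\Omega^\infty\Sigma^\infty\mathbb{RP}^2\to BO$ determined by $1-L$. On $Z_n$ it is the virtual bundle $\bigoplus_{i=1}^n(1-L_i)$, with $\Sigma_n$ permuting the summands.

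**Proposition 4.2.** *Let $B$ be the suspension of a connected finite complex. For any map $B\to Z$, the pulled-back classes satisfy $y=ux$ in $\widetilde{KO}(B)_{(2)}$, for a unit $u\in\mathbb Z_{(2)}$.*

*Proof.* *Step 1: power operations.* Replace $\mathcal C(n)$ by an equivalent finite free $\Sigma_n$-complex. Apply Proposition 3.1 to $S^4\#E_n$, cut along the boundaries of the little discs.

The central component is pulled back from $\mathcal C(n)/\Sigma_n$. Its degree is $1$, as one sees by setting all labels equal to the base point, where the whole family is trivial.

The other components contribute the $n$-fold product of $\widehat F_{E_1}$, with $\Sigma_n$ permuting the factors. Approximate $\widehat F_{E_1}$ by a map from a trivial bundle $V$ to itself. The external power operation $\mathcal P^n$ is given by graded tensor powers of complexes [At1]. It is natural and multiplicative, and it takes $u_V$ to a Thom class of the $n$-fold product. Applying it to (3) gives
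$$\delta(E_n)=\mathcal P^n\delta(E_1).$$

*Step 2: characters.* Put $d=1+4m$. The class $\delta(E_1)$ comes from
$$\tilde\delta=1+m(1-\lambda)(1-L)\in RO(G\times\mathbb Z/2).$$
The character of $\tilde\delta$ is $d$ at $(\gamma,-1)$ for $\gamma\notin S^1$, and it is $1$ elsewhere.

The space $Z_n$ carries a principal bundle for the group $\Gamma_n=\mathbb Z/2\wr\Sigma_n$ of signed permutations. So $\delta(E_n)$ comes from $\mathcal P^n\tilde\delta\in RO(G\times\Gamma_n)$. The character of this element at $(\gamma,w)$ is
$$\prod_{\text{cycles }c\text{ of }w}\tilde\delta(\gamma^{|c|},\varepsilon_c),$$
where $\varepsilon_c$ is the product of the signs along $c$.

Let $\nu(w)$ be the number of cycles of odd length with $\varepsilon_c=-1$. The product is $1$ for $\gamma\in S^1$, and $d^{\nu(w)}$ otherwise. Hence $y(E_n)$ comes from the virtual representation of $\Gamma_n$ with character $(d^{\nu(w)}-1)/2$.

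If $w$ has 2-power order, its odd cycles have length one. The character of $x$ at $w$ is then $2\nu(w)$. Fix $n_0\geq1$ and put
$$p(T)=\sum_{i=1}^{n_0}\frac{2^{i-1}m^i}{i!}\,T(T-2)\cdots(T-2i+2).$$
The 2-adic valuation of $i!$ is at most $i-1$, so $p\in\mathbb Z_{(2)}[T]$. Moreover $p(0)=0$, and $p'(0)\equiv m\pmod 2$ is a unit. By the binomial theorem,
$$p(2\nu)=(d^\nu-1)/2\qquad\text{for }0\le\nu\le n_0 .$$

So for $n\le n_0$ we have $y=p(x)$ in the 2-local representation ring of a Sylow 2-subgroup of $\Gamma_n$. Pullback to a cover of odd degree is injective on $KO_{(2)}$, by transfer. Therefore $y=p(x)$ in $KO(Z_n)_{(2)}$.

*Step 3: passing to $Z$.* Let $Z^{\le n}\subset Z$ be the image of $Z_n$. We show by induction on $n\le n_0$ that $y-p(x)$ vanishes 2-locally on $Z^{\le n}$. If it vanishes on $Z^{\le n-1}$, it comes from a class on
$$Z^{\le n}/Z^{\le n-1}=\mathcal C(n)_+\wedge_{\Sigma_n}(\mathbb{RP}^2)^{\wedge n}.$$
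That class pulls back to zero on $Z_n$, by Step 2. The map from $(Z_n)_+$ to this quotient has a stable section: apply the extended power functor [LMS] to a stable section of $\mathbb{RP}^2_+\to\mathbb{RP}^2$. So the class is zero.

Finally, the map $B\to Z$ lands in some $Z^{\le n_0}$. Products of reduced classes vanish on a suspension, so $y=p'(0)x$ on $B$. ∎

### 4.3 The Adams map

We need the classical fact that the Adams self-map exists after only four suspensions. We include the argument.

**Lemma 4.3.** *There is a map $v:\Sigma^{12}\mathbb{RP}^2\to\Sigma^4\mathbb{RP}^2$ inducing an isomorphism on $\widetilde{KO}^*$.*

*Proof.* By Toda [To], the 2-primary part of $\pi_{12}(S^5)$ is $\mathbb Z/2$, and its generator $\sigma'''$ stabilises to the element of order two in $\pi_7^s$. Also $\pi_{13}(S^5)=\mathbb Z/2$ injects into $\pi_8^s=(\mathbb Z/2)^2$.

Put $M=S^{12}\cup_2e^{13}$. The cofibre sequence of $M$ now shows that stabilisation is injective on $[M,S^5]$. Extend $\sigma'''$ to a map $\bar\sigma:M\to S^5$.

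Stably, twice the identity of $M$ is $\eta$ from the top cell to the bottom cell. Also $\sigma'''\eta$ is stably zero, since $\sigma'''$ is stably divisible by $2$. Hence the composite of $\bar\sigma$ with the degree-two map of $S^5$ is null.

A null-homotopy gives a map $v:\Sigma M\to S^5\cup_2e^6$. Its component from the bottom cell to the top cell is $\Sigma\sigma'''$, which has complex $e$-invariant $1/2$. By [Ad2, §12], $v$ is a $K$-equivalence. It is then a $KO$-equivalence, by the cofibre sequence $\Sigma KO\xrightarrow{\eta}KO\to K$ and the nilpotence of $\eta$. ∎

*Proof of Theorem D.* For $k=0$ use Lemma 4.1. For $k\geq1$, iterate $v$ to obtain $v^k:\Sigma^4M_k\to\Sigma^4\mathbb{RP}^2$. Its adjoint $M_k\to Z$ pulls $x$ back to $(v^k)^*(1-L)$, which generates $\widetilde{KO}(M_k)$. By Proposition 4.2, $y$ is a generator too. ∎

Since $\widetilde{KSp}(M_k)=0$, Lemma 2.2(1) shows that these bundles satisfy
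$$\delta=1+(1-\lambda)y. \tag{6}$$

## 5. Proofs of Theorems A and B

Fibrewise psc metrics on an $X$-bundle are the sections of an associated bundle with fibre $\mathcal R^+(X)$. The obstruction to extending a section over a cell of dimension $i+1$ lies in $\pi_i\mathcal R^+(X)$.

Let $\gamma_k\in\pi_{8k+1}B\mathcal D$ be the restriction of the bundle of Theorem D to the bottom cell. Let $\gamma_k'\in\pi_{8k+2}B\mathcal D$ be the image under $Z\to B\mathcal D$ of the adjoint of
$$S^{8k+6}\xrightarrow{\ \eta\ }S^{8k+5}\subset\Sigma^4M_k\xrightarrow{\ v^k\ }\Sigma^4\mathbb{RP}^2 .$$
Both classes are killed by $2$.

A generator of $\widetilde{KO}(M_k)$ is nonzero on the bottom cell, and multiplication by $\eta$ is an isomorphism $KO_{8k+1}\to KO_{8k+2}$. So Theorem D and Proposition 4.2 give
$$y(\gamma_k)\ne0\in KO_{8k+1}=\mathbb Z/2,\qquad y(\gamma'_k)\ne0\in KO_{8k+2}=\mathbb Z/2. \tag{7}$$

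### Proof of Theorem A

Under $\pi_i\mathcal D=\pi_{i+1}B\mathcal D$, put
$$\vartheta_{8k}=\gamma_k,\qquad \vartheta_{8k+1}=\gamma_k',\qquad \vartheta_{8k+2}=\gamma'_k\circ\eta,$$
and, for $k\geq1$, put $\vartheta_{8k+7}=\gamma_k\circ\sigma$. Here $\eta$ and $\sigma$ are the Hopf maps or their suspensions. As $B\mathcal D$ is an H-space, precomposition is additive, so all these elements are killed by $2$.

The class $y$ is natural, so it is additive on homotopy groups. By (7), $\gamma_k$ and $\gamma_k'$ generate direct summands.

If the orbit map killed $\vartheta_i$, the associated $X$-bundle over $S^{i+1}$ would have a fibrewise psc metric. By Lemma 2.1, its monopole map would be equivalent to a linear isomorphism. We rule this out in each case. Taking $X=S^4$ then shows that the order of $\vartheta_i$ is exactly two.

*The cases $i\equiv0,1$.* The degree would be $1$. This contradicts (7) and Corollary 3.2(1).

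For the other cases we use the following observation. Let $f$ be a finite-dimensional quaternionic admissible map over $S^n$. Suppose that its pullback along $a:S^{n'}\to S^n$ is equivalent to a linear isomorphism. Then a stabilisation of $f$ extends over $S^n\cup_ae^{n'+1}$.

Indeed, stabilise so that the source bundle is trivial, and use the homotopy to extend $f$ over the mapping cylinder. At the free end, the map is isomorphic to the identity of a trivial bundle, which extends over the cone.

*The case $i=8k+2$.* We would obtain a map over $S^{8k+2}\cup_\eta e^{8k+4}=\Sigma^{8k}\mathbb{CP}^2$ whose class $y$ is nonzero on the bottom cell. By Lemma 2.2(2), the complexification of $y$ vanishes, so $2y=0$. But $\widetilde{KO}(\Sigma^{8k}\mathbb{CP}^2)\cong\mathbb Z$. Hence $y=0$, a contradiction.

*The case $i=8k+7$, $k\ge1$.* Put $Y=S^{8k}\cup_\sigma e^{8k+8}$. We would obtain a map over $\Sigma Y$ whose class $y$ is nonzero on the bottom cell. Since $\widetilde{KSp}(\Sigma Y)=0$, Lemma 2.2(1) gives $\psi^3y=y$.

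Choose a basis $a,a'$ of $\widetilde{KO}(Y)\cong\mathbb Z^2$, with $a'$ coming from the top cell. The real $e$-invariant of $\sigma$ has order $240$ [Ad2]. Therefore
$$\psi^3a=3^{4k}a+3^{4k}(3^4-1)\tfrac{n}{240}\,a',\qquad\psi^3a'=3^{4k+4}a',$$
with $n$ odd. The coefficient of $a'$ in $\psi^3a$ is thus odd.

The group $\widetilde{KO}(\Sigma Y)\cong(\mathbb Z/2)^2$ has basis $\eta a,\eta a'$. The operation $\psi^3$ sends $\eta a$ to $\eta a+\eta a'$ and fixes $\eta a'$. So no class that is nonzero on the bottom cell is fixed by $\psi^3$. This is a contradiction. ∎

### Proof of Theorem B

Suppose that $\pi_{8k}$ and $\pi_{8k+1}$ of $(\mathcal R^+(X),g_0)$ are both trivial.

*The case $X=S^2\times S^2$.* Let $E\to M_k$ be the bundle of Theorem D. The positive-dimensional cells of $M_k$ have dimensions $8k+1$ and $8k+2$, so $X\#E$ has a fibrewise psc metric. By Lemma 2.1 its degree is $1-\lambda$. By Corollary 3.2(2) and (6), its degree is also
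$$(1-\lambda)\big(1+(1-\lambda)y\big)=(1-\lambda)(1+2y).$$
Hence $2y=0$. This is impossible, since $y$ has order four.

*The definite case.* Orient $X$ as $\#^l\overline{\mathbb{CP}}{}^2$. Choose the spin$^c$ structure whose first Chern class is the sum of the standard generators. Its Dirac index is zero. The connected sum of the complex conjugations is an isometry of $g_0$, and it conjugates this spin$^c$ structure.

Isotope this isometry to a diffeomorphism $c$ that is the identity near the chosen disc. Lift $c$ antilinearly to the spinor bundles. After a gauge transformation, we may assume that the lift is $j$ near the disc. It then commutes with the action of $\mathcal D$.

Let $E\to S^{8k+1}$ be classified by $\gamma_k$. Together, $c$ and $E$ define a twisted spin$^c$ family over $S^1\times S^{8k+1}$. Its restriction to $S^1$ is the mapping torus of $c$, which has a fibrewise psc metric. By our assumption, this metric extends over the two remaining cells. By Lemma 2.1, the monopole map of the family is equivalent to a linear isomorphism.

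By Proposition 3.1, this monopole map is also equivalent to the sum of two maps.

* The first comes from the punctured $X$ over $S^1$. It is equivalent to a linear isomorphism, by Proposition 3.1 and Lemma 2.1 applied to the mapping torus of $c$.
* The second is the mapping torus of $j$ acting on $\widehat F_E$. Its nonequivariant KO-degree is obtained from (6) by replacing $\lambda$ with the Möbius bundle $L$ over $S^1$. It equals $1+(1-L)y(\gamma_k)$.

So the second map is equivalent to a real linear isomorphism. A linear isomorphism between spin vector bundles has KO-degree $\pm\ell$, where $\ell$ is the line bundle comparing the two spin structures. Hence $1+(1-L)y(\gamma_k)$ is the class of a line bundle.

This line bundle is trivial on $S^1\vee S^{8k+1}$, hence trivial. But $(1-L)y(\gamma_k)$ is the nonzero element of the direct summand $\widetilde{KO}(S^{8k+2})$. This is a contradiction. ∎

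## 6. Proof of Theorem C

Let $X=X_{b,l}$. On $S^2\times S^2$ take the rotation by $\pi$ of the first factor. On $\overline{\mathbb{CP}}{}^2$ take complex conjugation. Let $\iota_0$ be the equivariant connected sum of these involutions at fixed points; for $b=l=0$, take the linear involution of $S^4$ fixing a 2-sphere. The Gromov–Lawson construction is equivariant, so we may take $g_0$ to be $\iota_0$-invariant.

Use the spin structure on each $S^2\times S^2$, and a spin$^c$ structure with $c_1$ a generator on each $\overline{\mathbb{CP}}{}^2$. Their sum has Dirac index zero and is conjugated by $\iota_0$. It therefore has a real structure [Bar, §2].

The anti-invariant part of $H^2(X;\mathbb R)$ is negative definite, so $\iota_0$ acts trivially on $H^+$. The harmonic curvature form for $g_0$ is thus anti-self-dual. The homotopy of Lemma 2.1 is equivariant and ends at a linear isomorphism, so $\iota_0$ has real degree $1$.

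Let $\iota_N$ be the equivariant connected sum of $\iota_0$ with $2^N$ copies of $(S^4,\tau)$. This is an involution of $X$. By (I1) and (I2), its real degree is
$$d=3^{2^N}.$$
For an involution $\iota$, write $X_\iota\to\mathbb{RP}^\infty$ for the Borel bundle $X\times_{\mathbb Z/2}S^\infty$.

**Lemma 6.1.** *The bundles $X_{\iota_N}$ and $X_{\iota_0}$ are isomorphic over $\mathbb{RP}^N$.*

*Proof.* Let $\varrho=\mathrm{diag}(1,1,-1,-1)$. Remove from $(S^4,\tau)$ a linear ball around a fixed point. By the disc theorem, the complement is a copy of $D^4$ on which $\tau$ agrees with $\varrho$ near the boundary. Its Borel bundle has structure group $\mathcal D\rtimes\langle\varrho\rangle$.

Such bundles, lifting the standard double cover of $\mathbb{RP}^\infty$, are classified by equivariant maps $u:S^\infty\to B\mathcal D$. Here $\mathbb Z/2$ acts on $B\mathcal D$ through conjugation by $\varrho$. The constant map classifies the linear bundle.

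Two little discs centred on the fixed plane of $\varrho$ define an equivariant multiplication on $B\mathcal D$. It induces addition on homotopy groups, and it corresponds to equivariant connected sum. So it suffices to show that, after squaring $N$ times, $u$ becomes equivariantly null-homotopic on $S^N$.

As $B\mathcal D$ is connected, we may assume that $u$ is constant on $S^0$. Suppose that an equivariant map on $S^\infty$ is constant on $S^{i-1}$, with $i\ge1$. The obstruction to deforming it to be constant on $S^i$ lies in $H^i(\mathbb Z/2;\pi_iB\mathcal D)$. This holds also for $i=1$, because $B\mathcal D$ is an H-space. Squaring the map doubles the obstruction, and this group is killed by $2$. Induction on $i$ completes the proof. ∎

**Lemma 6.2.** *The bundle $X_{\iota_N}$ has no fibrewise psc metric over $\mathbb{RP}^{N'}$, where $N'=2(N+b+3)$.*

*Proof.* The real structure $I$ gives this bundle a twisted spin$^c$ structure. For an $\iota_N$-invariant metric, its monopole map is the Borel construction of an $\langle I\rangle$-equivariant map.

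Let $f$ be a finite-dimensional approximation of that equivariant map, from $V$ to $W\oplus H$. The spaces $V$ and $W$ are complex vector spaces of equal dimension with real structures, so we identify them. As $I$ is antilinear and $\iota_N$ acts trivially on $H^+$, we have $H=L^{\oplus b}$.

Regard $f\oplus f$ as a map from $V\otimes\mathbb C$ to $(W\oplus H)\otimes\mathbb C$. Define its degree $\Delta\in R(\mathbb Z/2)$ using complex Thom classes. The fixed-point calculation of §4.1 gives
$$\Delta(I)=2^bd^2,$$
where $2^b$ is the character of the Euler class of $H\otimes\mathbb C$. Real linear isomorphisms become complex linear after doubling. So the image of $\Delta$ in $K(\mathbb{RP}^{N'})$ depends only on the equivalence class of the monopole map of the family.

Suppose that there is a fibrewise psc metric. By Lemma 2.1, the monopole map is equivalent to $(D,\zeta)$, with $D$ invertible near the zeros of $\zeta$. There $D\otimes\mathbb C$ identifies the two Thom classes. The degree is therefore the pullback of the Thom class of $H\otimes\mathbb C$ by a section, which is the Euler class $(1-L)^b$.

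So $\Delta-(1-L)^b$ maps to zero in $K(\mathbb{RP}^{N'})$, and in particular it has rank zero. Its character at $I$ then shows that
$$\Delta-(1-L)^b=2^{b-1}(d^2-1)(1-L).$$
The 2-adic valuation of $d^2-1=9^{2^N}-1$ is $N+3$, so the coefficient has valuation $N+b+2$. But $1-L$ has order $2^{N'/2}=2^{N+b+3}$ in $K(\mathbb{RP}^{N'})$ [Ad1]. This is a contradiction. ∎

*Proof of Theorem C.* By Lemma 6.1, the invariant metric $g_0$ gives a fibrewise psc metric on $X_{\iota_N}$ over $\mathbb{RP}^N$. If $\pi_i(\mathcal R^+(X),g_0)$ vanished for all $N\le i\le N'-1$, this metric would extend cell by cell over $\mathbb{RP}^{N'}$. That contradicts Lemma 6.2. Finally, $N'-1=2N+2b+5$. ∎
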